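\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[left=2.1cm,right=2.1cm]{geometry}
\usepackage[colorlinks=true,allcolors=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\m}{\mathtt{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
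\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\op}{\omega\cdot\partial_\varphi}

\begin{document}

\title{Non-perturbative reducibility of wave operators on time-periodic spherically symmetric spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Klein-Gordon equation on a time-periodic, spherically symmetric spacetime with compact slices, in any dimension. The metric need not be close to a stationary one, and no symmetry is imposed on the solutions. We assume that the radial light rays have Diophantine rotation numbers and, when there is a centre of symmetry, that one average, the \emph{twist}, is non-zero. We prove that the equation is reducible for all masses outside a set of Hausdorff dimension zero: apart from finitely many hyperbolic modes, every solution is almost-periodic in every Sobolev space containing its data. If the twist is positive, there is no hyperbolic mode for all $\m\ge0$ outside a set of finite measure. The results extend to a class of asymptotically Anti-de-Sitter metrics, where the Einstein-scalar field equations force the twist to be positive. The proof starts from the null coordinates of Chatzikaleas-Smulevici and turns KAM tori of nearly radial light rays into barriers for the transfer of energy.
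\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\noindent
Let $M$ be one of the following manifolds:
\begin{itemize}[leftmargin=9mm]
\item[(A)] $M=\Sp^1\times\Sp^{d-1}$, $d\ge2$, with $O(d)$ acting on the second factor, or $M=\Sp^1$, $d=1$, with no group action;
\item[(B)] $M=\Sp^d$, $d\ge2$, with $O(d)$ fixing the two poles.
\end{itemize}
We are interested in the complex valued solutions on $\R_t\times M$ of
\begin{equation}\label{eq:KG}
\left(\square_g-\m-V_0\right)\psi=0,\qquad \m\in\R .
\end{equation}
Here $g$ is a smooth Lorentzian metric whose slices $\{t=\mathrm{const}\}$ are spacelike and $V_0$ is a smooth real function. Both are $O(d)$-invariant and $1$-periodic in $t$. Nothing is assumed about their size, and $\psi$ is arbitrary. The equation is \emph{reducible} if a periodic change of unknown, bounded on the Sobolev spaces, makes it autonomous and diagonal up to a finite dimensional block. Since the metric depends on time, this is a problem with a perturbation of \emph{maximal order}. \\ \\
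For $d=1$, Berti-Feola-Procesi-Terracina \cite{BFPT} proved reducibility for small quasi-periodic perturbations of maximal order, under parity and reversibility conditions and after removing a set of frequencies of small measure. Chatzikaleas-Smulevici \cite{CS} then observed that the top order part of that reduction is a passage to \emph{null coordinates}. Quasi-periodic solutions of quasi-linear Klein-Gordon equations on an interval have since been constructed in \cite{Xue}. In higher dimension, the reducibility results we know of concern small perturbations which either have lower order, as in \cite{GP}, or have a principal part independent of the space variables, as in \cite{Mon}. Large perturbations are understood for the massless equation in a one-dimensional oscillating cavity, which is solved by characteristics \cite{Cooper,LP}. With a mass, exponential growth in resonant cavities is proved in \cite{DD}. For other driven systems, the general methods that allow large perturbations give absence of absolutely continuous spectrum \cite{How} or $t^\epsilon$ bounds \cite{BGMR}, but not boundedness. \\ \\
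The motivation given in \cite{CS} is the wave operator of time-periodic, spherically symmetric perturbations of Anti-de-Sitter space (AdS). The purpose of this article is to prove reducibility on time-periodic spherically symmetric spacetimes in every dimension, for all angular momenta at once, and without smallness.

\subsection{Null coordinates, twist and the main theorems}
A light ray is \emph{radial} if it is orthogonal to the orbits of $O(d)$. It travels along a circle $\R/2\pi\Z$, which is the first factor in case (A) and a great circle through the poles in case (B). There it solves one of two equations $\dot x=c_\pm(t,x)$, with $c_-<c_+$. The \emph{rotation numbers}
\[
\alpha_\pm:=\lim_{t\to\infty}\frac{x(t)}{2\pi t}
\]
do not depend on the ray. We assume that they are Diophantine, that is $|l+\alpha_\pm j|\ge\gamma|j|^{-\iota}$ for some $\gamma,\iota>0$ and all integers $l$ and $j\ne0$. By Lemma \ref{lem:null}, there are then global coordinates in which
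\begin{equation}\label{eq:null}
g=\Omega^2\left(-d\tau^2+(dR-b\,d\tau)^2+\rho^2d\sigma^2\right).
\end{equation}
Here $d\sigma^2$ is the round metric of $\Sp^{d-1}$, $\Omega$ and $\rho$ are functions of $(\tau,R)$ which are periodic in $\tau$, and $b$ is a constant. In case (B), $b=0$ and $R\in[0,\pi]$. We set
\begin{equation}\label{eq:W}
W:=\rho^{-2}\ \text{ in case (A)},\qquad W:=\rho^{-2}-\sin^{-2}R\ \text{ in case (B)},
\end{equation}
with $W:=1$ if $d=1$. This is a smooth function, and we call its average $\av{W}$ with respect to $d\tau\,dR$ the \emph{twist}. It is always positive in case (A). Finally, let
\[
\|\psi[t]\|_s:=\|\psi(t)\|_{H^{s+1/2}(M)}+\|\partial_t\psi(t)\|_{H^{s-1/2}(M)},
\]
so that $s=1/2$ corresponds to the energy.

\begin{theorem}[Reducibility]\label{th:main}
Assume that $\alpha_\pm$ are Diophantine and, in case (B), that $\av W\neq0$. There exists a set $\cE\subset\R$ of Hausdorff dimension zero such that the following holds for every $\m\notin\cE$. There are a finite dimensional space $\cF$ of smooth solutions of \eqref{eq:KG} and smooth solutions $(\psi_j)_{j\ge1}$ with these properties.
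\begin{itemize}[leftmargin=5.5mm]
\item (Floquet solutions) $\psi_j(t+1,\cdot)=e^{i\theta_j}\psi_j(t,\cdot)$, with $\theta_j\in[0,2\pi)$.
\item (Hyperbolic modes) The translation $t\mapsto t+1$ preserves $\cF$ and has no eigenvalue of modulus one on it.
\item (Expansion) For any $s\ge0$, every solution with $\|\psi[0]\|_s<\infty$ has a unique expansion $\psi=\psi_\cF+\sum_jc_j\psi_j$ with $\psi_\cF\in\cF$, convergent in this norm, and
\begin{equation}\label{es:main}
C_s^{-1}\sum_{j\ge1}j^{2s/d}|c_j|^2\le\|(\psi-\psi_\cF)[t]\|_s^2\le C_s\sum_{j\ge1}j^{2s/d}|c_j|^2,\qquad\forall t\in\R.
\end{equation}
\end{itemize}
In particular, $\psi-\psi_\cF$ is bounded and almost-periodic in the norm $\|\cdot\|_s$.
\end{theorem}

\noindent
The unknowns $z_j=e^{i\theta_jt}c_j$ are obtained from $\psi[t]$ by a periodic linear map and solve $\dot z_j=i\theta_jz_j$, which is the usual formulation of reducibility. Hyperbolic modes already occur for Hill's equation. The next result shows that they are absent for most masses.

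\begin{theorem}[Sobolev stability]\label{th:stab}
Assume that $\alpha_\pm$ are Diophantine and, in case (B), that $\av W>0$. There exists a set $\cE^\star\subset[0,\infty)$ of finite Lebesgue measure, with
\[
|\cE^\star\cap[\m_0,\infty)|\le C_N\,\m_0^{-N},\qquad\forall N,\ \forall\m_0\ge1,
\]
such that, for $\m\in[0,\infty)\setminus\cE^\star$, the conclusion of Theorem \ref{th:main} holds with $\cF=\{0\}$. Thus all solutions are almost-periodic and $\sup_{t\in\R}\|\psi[t]\|_s\le C_{s,\m}\|\psi[0]\|_s$ for all $s\ge0$.
\end{theorem}

\noindent
Part of the argument needs neither periodicity nor a condition on the mass. It applies to any quasi-periodic metric which admits null coordinates, such as the small perturbations treated in \cite{CS}.

\begin{theorem}[Quasi-periodic metrics, all masses]\label{th:qp}
Let $g$ be a smooth metric of the form \eqref{eq:null}, where $\Omega$, $\rho$, $V_0$ are smooth functions of $(\omega\tau,R)$, $\omega\tau\in\T^\nu$. Assume that the vectors $(\omega,b\pm1)$ are Diophantine and that $\av W\ne0$. Then, for all $\m\in\R$ and $s,\epsilon>0$, the solutions of \eqref{eq:KG} verify
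\begin{equation}\label{es:qp}
\|\psi[\tau]\|_s\lesssim\|\psi[0]\|_s+(1+|\tau|)^\epsilon\sup_{|\tau'|\le|\tau|}\|\psi[\tau']\|_0 .
\end{equation}
\end{theorem}

\begin{remark}
The set $\cE$ may contain a dense $G_\delta$ subset of $(0,\infty)$. Take $g=(2+\cos\omega\tau)(-d\tau^2+dR^2+d\sigma^2)$ on $\R\times\T^2$, with $\omega$ Diophantine and $\omega^2$ irrational, and choose $V_0$ so that $V=0$ in \eqref{eq:model} below. The Fourier modes solve Mathieu's equation
\[
y''+(j_1^2+j_2^2+2\m+\m\cos\omega\tau)y=0 .
\]
For $\m\ne0$ its $l$-th instability interval is non-empty, and both ends are $l^2\omega^2/4+o(1)$ as $l\to\infty$, locally uniformly in $\m$ \cite{MW}. The numbers $l^2\omega^2/4-j_1^2-j_2^2$ are dense in $\R$, by the solution of the Oppenheim conjecture \cite{DM}. Hence, for each $N$, the masses having an unstable mode with $j_1^2+j_2^2>N$ form a dense open set. By Baire's theorem, a generic mass has infinitely many unstable modes.
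\end{remark}

\begin{remark}
Theorems \ref{th:main} and \ref{th:stab} appear to be new even for $d=1$. In contrast with \cite{BFPT,CS}, they are limited to one time frequency and to equations without non-geometric first order terms, and we do not prove tame estimates. The condition $\av W\ne0$ is open and dense, since $\rho$ can be modified without affecting the radial rays.
\end{remark}

\subsection{Applications to time-periodic asymptotically AdS spacetimes}
In the gauge of \cite{BR,MR}, consider, for $d\ge2$,
\begin{equation}\label{eq:ads}
g=\frac1{\cos^2x}\left(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\,d\sigma^2\right),\qquad x\in[0,\pi/2).
\end{equation}
We assume that $A>0$ and $\delta$ are smooth functions of $(t,\cos2x)\in\R/\Z\times[-1,1]$ and that $A=1$ at $x=0$ and $x=\pi/2$. Thus the metric is even at infinity. The rotation numbers are those of $\dot x=\pm Ae^{-\delta}$. The twist is defined as in case (B), now with $R\in[0,\pi/2]$. For an integer $k\ge2$, we consider
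\begin{equation}\label{eq:KGads}
\left(\square_g-\mu_k-(\m+V_0)\cos^2x\right)\psi=0,\qquad\mu_k:=\frac{(k-2)^2-d^2}4,
\end{equation}
where $V_0$ has the same regularity as $A$. The Breitenlohner-Freedman, conformal and zero masses correspond to $k=2$, $k=3$ and $k=d+2$. We regard $\widehat\psi:=(\cos x)^{-(d+k-2)/2}\psi$ as an $O(k)$-invariant function on
\begin{itemize}[leftmargin=9mm]
\item[(C)] $M=\Sp^{d+k-1}=\{(\sin x\,\sigma,\cos x\,\sigma')\}\subset\R^d\times\R^k$, with the action of $O(d)\times O(k)$,
\end{itemize}
and we define $\|\psi[t]\|_s$ as the norm of $\widehat\psi$. This encodes the Dirichlet condition at infinity.

\begin{theorem}[Reducibility in AdS]\label{th:ads}
Assume that the rotation numbers of \eqref{eq:ads} are Diophantine and that $\av W\neq0$. Then the conclusion of Theorem \ref{th:main} holds for \eqref{eq:KGads}, and \eqref{es:qp} holds for every $\m$. If $\av W>0$, the conclusion of Theorem \ref{th:stab} holds as well.
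\end{theorem}

\begin{prop}\label{prop:twist}
Assume that \eqref{eq:ads} has Diophantine rotation numbers and solves $\mathrm{Ric}(g)=-d\,g+d\Phi\otimes d\Phi$ for a non-constant real function $\Phi(t,x)$. Then $\av W>0$.
\end{prop}

\noindent
For time-periodic Einstein-scalar field spacetimes of this class, of the kind found numerically in \cite{MR}, only the Diophantine condition is therefore left. We do not construct such spacetimes here, and $\psi$ is a test field. Note also that the parameter $\m$ in \eqref{eq:KGads} multiplies a potential which decays at infinity.

\subsection{Comments on the proof}
There are three steps. First, the null geodesic flow can be chaotic, but a ray whose energy is much larger than its angular momentum is nearly radial. In that region we find an invariant torus in every dyadic range of energy, with uniform bounds. This is the mechanism by which Moser's curves \cite{Moser} prevent Fermi acceleration, and it is related to Herman's last geometric theorem \cite{FK}. A normal form near each torus, in the spirit of the quasimode constructions of \cite{CdV}, gives an almost conserved projector.

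Second, at fixed Floquet exponent the mass is an eigenvalue of a symmetric operator. We show that, for most masses, all the approximate Floquet solutions with a given multiplier have nearly the same ratio of charge to $L^2$ norm, and that this ratio is not too small. This replaces the Melnikov conditions and needs no smallness. It plays the role of the elimination of double resonances in Anderson localization \cite{BG}.

Third, the sign of this ratio yields a positive conserved norm, by Krein's theory \cite{YS} and resolvent bounds of the type found in \cite{LMM}. Its size is comparable to the frequency, so that very different frequencies cannot resonate.

\subsection{Overview of the paper}
Section \ref{se:prel} collects the tools. In Section \ref{se:null} we construct the coordinates, reduce all three cases to one equation and prove Proposition \ref{prop:twist}. The projectors are built in Section \ref{se:bar}, which ends with the proof of Theorem \ref{th:qp}. The excluded masses are defined in Section \ref{se:mass}, and Theorems \ref{th:main}, \ref{th:stab} and \ref{th:ads} are proved in Section \ref{se:red}.

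\section{Preliminaries}\label{se:prel}
\subsection{Basic notations}
We treat cases (A), (B), (C) together. We write $n=\dim M$, and $\Delta_M$ for the Laplacian of the standard metric. \emph{Invariant} means invariant under $O(d)$, or under $O(d)\times O(k)$ in case (C). In case (C), $L^2(M)$ and $H^s(M)$ denote the subspaces of $O(k)$-invariant functions. In all cases, $-\Delta_M$ then has $\simeq E^d$ eigenvalues below $E^2$. In case (C) this holds because the $O(k)$-invariant polynomials on the sphere are the polynomials in the first $d$ coordinates.

Let $\cL=-\Delta_{\Sp^{d-1}}$ be the Casimir operator of $O(d)$, with $\cL=0$ if $d=1$. Let $\cL'$ be that of $O(k)$ in case (C), and $\cL'=0$ otherwise. Their principal symbols are denoted by $\ell$ and $\ell'$. Invariant operators commute with both, and $\cL\le-\Delta_M$. We also set
\begin{align*}
\Delta_0&:=\partial_R^2,& K&:=-i\partial_R,& I&:=\xi_R&&\text{in case (A)},\\
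\Delta_0&:=\Delta_M,& K&:=\sqrt{-\Delta_M+\tfrac{(n-1)^2}4}-\tfrac{n-1}2,& I&:=|\xi|&&\text{in cases (B), (C)}.
\end{align*}
The operator $K$ has integer spectrum and principal symbol $I$.

We write $O(E^{-\infty})$ for a quantity, or an operator on $L^2$, of norm at most $C_NE^{-N}$ for all $N$. For operators depending on $\varphi\in\T^\nu$, we use the norms
\[
|X|_N:=\max_{|a|+j\le N}\ \sup_\varphi\|\partial_\varphi^a\ad_K^jX(\varphi)\| .
\]
These are the $C^N$ norms of $e^{i\vartheta K}X(\varphi)e^{-i\vartheta K}$ on $\T^{\nu+1}$. The $j$-th Fourier coefficient in $\vartheta$ shifts $K$ by $j$. Hence, if $S,S'\subset\Z$ are at distance at least $w\ge1$,
\begin{equation}\label{es:decay}
\|\one_S(K)X\one_{S'}(K)\|\lesssim w^{1-N}|X|_N,\qquad N\ge2 .
\end{equation}

\subsection{Diophantine vectors and circle diffeomorphisms}
A vector $(\omega,\alpha)\in\R^{\nu+1}$ is \emph{Diophantine} if $|\omega\cdot l+\alpha j|\ge\gamma|(l,j)|^{-\iota}$ for some $\gamma,\iota>0$ and all $(l,j)\in\Z^{\nu+1}\setminus\{0\}$. The operator $\op+\alpha\partial_\vartheta$ can then be inverted on functions of zero mean, with a fixed loss of derivatives. We use the following result as a black box.

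\begin{theorem}[Herman \cite{Herman}, Yoccoz \cite{Yoccoz}]\label{th:HY}
An orientation preserving $C^\infty$ diffeomorphism of the circle with Diophantine rotation number is $C^\infty$ conjugate to a rotation.
\end{theorem}

\subsection{Pseudo-differential operators}
We need two standard calculi \cite{Shubin,Zworski}. In both, operators depend smoothly on $\varphi$ and belong to bounded families. Invariant symbols are quantized by invariant operators, by averaging over the group, and real symbols by symmetric operators.

For $\lambda\ge0$, let $\Lambda:=(1+\lambda^2-\Delta_M)^{1/2}$. The class $\Psi^r$ consists of the operators whose symbols verify $|\partial_x^a\partial_\xi^{a'}p|\lesssim(1+|\xi|+\lambda)^{r-|a'|}$. If $X\in\Psi^{-\infty}$, then $\Lambda^NX\Lambda^N$ is bounded for all $N$.

For $\hbar=1/E$, the class $\Psi_\hbar$ consists of the semiclassical operators of order zero which are microsupported in a fixed compact subset of $T^*M\setminus0$. It contains $\chi(-\hbar^2\Delta_M)$ for $\chi\in C_c^\infty(0,\infty)$. It is stable under products, under multiplication by $\hbar K$, $\hbar^2\cL$, $\hbar^2\cL'$, and under $\ad_K$. Its elements thus have bounded norms $|\cdot|_N$. An element with zero principal symbol lies in $\hbar\Psi_\hbar$, and $\frac i\hbar[\cdot,\cdot]$ corresponds to the Poisson bracket. We use Egorov's theorem in the following form \cite[Chapters 11 and 15]{Zworski}. Let $i\hbar\partial_s\cT_s=\cG_s\cT_s$, $\cT_0=1$, with $\cG_s\in\Psi_\hbar$ self-adjoint and $s\in[0,1]$. If $X\in\Psi_\hbar$, then $\cT_s^*X\cT_s\in\Psi_\hbar$, and its principal symbol is that of $X$ composed with the classical flow.

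\subsection{Invariant functions near the radial covectors}

\begin{lemma}\label{lem:chart}
For $c_1>0$ small, the set $\cR:=\{1/2<I<3,\ \ell<c_1,\ \ell'<c_1\}\subset T^*M$ carries a smooth invariant angle $\vartheta$, defined modulo $2\pi$ (modulo $\pi$ in case (C)), with the following properties.
\begin{enumerate}[leftmargin=7mm]
\item The smooth invariant functions on $\cR$ are the smooth functions of $(\vartheta,I,\ell,\ell')$, and bounded families correspond to bounded families. An invariant function $f(R)$ on $M$, extended evenly in cases (B) and (C), equals $f(\vartheta)$ on $\{\ell=\ell'=0\}$.
\item The flow of an invariant Hamiltonian $h$ preserves $\ell,\ell'$ and verifies $\dot\vartheta=\partial_Ih$, $\dot I=-\partial_\vartheta h$.
\item Let $\Gamma=\{I=I_*,\ \ell=\ell_*,\ \ell'=0\}$, with $I_*\in[1,2]$ and $0\le\ell_*\le c_1/2$. An invariant $f\in C_c^\infty(T^*M\setminus0)$ which vanishes on $\Gamma$ can be written as
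\[
f=f_1(I-I_*)+f_2(\ell-\ell_*)+f_3\ell',
\]
with $f_i$ invariant and bounded in $C_c^\infty(T^*M\setminus0)$, uniformly in $I_*,\ell_*$. If also $\partial_If=0$ on $\Gamma$, then $I-I_*$ can be replaced by $(I-I_*)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (A), take $\vartheta=R$. An invariant function is a smooth function of $(R,\xi_R,y)$ which is even in $y=\pm\sqrt\ell$. By Whitney's theorem on even functions \cite{Whitney}, it is smooth in $\ell$, with bounds.

In cases (B) and (C), a covector determines a great circle in $\R^d\times\R^k$, where $k=1$ in case (B). On the plane of this circle, the squared length of the $\R^d$-component is a quadratic form. Write its eigenvalues as $y^2\le1-y'^2$. Diagonalizing it, we see that the covector is equivalent under the group to $(c(\vartheta),Ic'(\vartheta))$, where
\[
c(\vartheta)=\cos\vartheta\,\big(ye_2,\sqrt{1-y^2}\,e_1'\big)+\sin\vartheta\,\big(\sqrt{1-y'^2}\,e_1,y'e_2'\big).
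\]
Here $e_i,e_i'$ are the canonical bases, and $y'=0$ in case (B). One has $\ell=I^2y^2(1-y'^2)$ and $\ell'=I^2y'^2(1-y^2)$. On $\cR$, the numbers $y,y'$ are therefore small and the two eigenvalues are distinct, so $\vartheta$ is smooth. In case (B) it is defined modulo $2\pi$, since the group fixes $e_1'$. Reflecting $e_2$ or $e_2'$ shows that invariant functions are even in $y$ and in $y'$, and Whitney's theorem gives (1).

In all cases, $\vartheta$ increases at unit rate along the flow of $I$, and $\ell,\ell'$ Poisson commute with all invariant functions. This gives (2). For (3), use Taylor's formula near $\Gamma$. Away from $\Gamma$ the three factors have no common zero, and a partition of unity concludes.
\end{proof}

\section{Null coordinates for time-periodic spherically symmetric metrics}\label{se:null}

\subsection{From AdS to the sphere}
To \eqref{eq:ads} we associate the metric
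\[
\widehat g:=-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\,d\sigma^2+\cos^2x\,d\sigma'^2 .
\]
It is smooth on $\R\times\Sp^{d+k-1}$, because $(A^{-1}-1)dx^2$ is a smooth multiple of $(d\cos2x)^2$. Let $\bar g=\cos^2x\,g$. On functions independent of $\sigma'$,
\[
\square_g=\cos^2x\left(\square_{\bar g}+(d-1)A\tan x\,\partial_x\right),\qquad\square_{\widehat g}=\square_{\bar g}-(k-1)A\tan x\,\partial_x .
\]
With $p=(d+k-2)/2$, one has $\mu_k=p(p-d)$ and therefore
\[
(\square_g-\mu_k)\big(\cos^px\,\widehat\psi\big)=\cos^{p+2}x\left(\square_{\widehat g}+p\,\frac{\square_{\bar g}\cos x}{\cos x}+\mu_k\frac{A\sin^2x-1}{\cos^2x}\right)\widehat\psi .
\]
Both potentials are smooth functions of $(t,\cos2x)$. Thus \eqref{eq:KGads} is equation \eqref{eq:KG} for $\widehat g$ and $\widehat\psi$, with a different $V_0$. This is what we mean by case (C) from now on.

\subsection{The change of coordinates}
The construction is that of \cite{CS}, with Theorem \ref{th:HY} in place of the perturbative straightening of vector fields.

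\begin{lemma}\label{lem:null}
Assume that $\alpha_\pm$ are Diophantine. There is an equivariant diffeomorphism $(t,x)\mapsto(\tau,R)$ of $\R\times M$ which turns $t\mapsto t+1$ into $\tau\mapsto\tau+T$, $T>0$, and puts the metric in the form \eqref{eq:null}, with an additional multiple of $d\sigma'^2$ in case (C). The function $W$ is smooth on $\R\times M$. With $\omega=2\pi/T$, the vectors $(\omega,b\pm1)$ are Diophantine.
\end{lemma}
\begin{proof}
Let $g_2$ be the Lorentzian metric induced on the cylinder $\R_t\times\Sp^1_x$ along which the radial rays travel. Away from the poles, the full metric is a warped product over $g_2$. Apply Theorem \ref{th:HY} to the time-one maps of $\dot x=c_\pm$, and extend the conjugacies as constants along the rays. This gives first integrals
\[
u_\pm=x-2\pi\alpha_\pm t+(\text{periodic}),\qquad\partial_xu_\pm>0,\qquad g_2=\Omega^2du_+du_- .
\]
Integrating $du_+\wedge du_-=\partial_xu_+\partial_xu_-(c_+-c_-)\,dx\wedge dt$ over the torus shows that $\alpha_+>\alpha_-$. Set
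\[
T:=\pi(\alpha_+-\alpha_-),\qquad b:=\frac{\alpha_++\alpha_-}{\alpha_+-\alpha_-},\qquad\tau:=\frac{u_--u_+}2,\qquad R:=\frac{u_++u_-}2+b\tau .
\]
Then $\tau-Tt$ and $R-x$ are periodic. The map $(t,x)\mapsto(\tau,R)$ induces a local diffeomorphism of tori of degree one, hence a diffeomorphism. Moreover $du_+du_-=-d\tau^2+(dR-b\,d\tau)^2$ and $b\pm1=\omega\alpha_\pm$.

In cases (B) and (C), $x\mapsto-x$ is an isometry, and we choose $u_-(t,x)=-u_+(t,-x)$. Then $b=0$, $\tau$ is even and $R-x$ is odd about $x=0$ and $x=\pi$. In case (C), $x\mapsto x+\pi$ is also an isometry. The conjugacy to an irrational rotation is unique up to a constant, so $u_+(t,x+\pi)=u_+(t,x)+\pi$ and the same parities hold about $x=\pi/2$. By Whitney's theorem, the map and its inverse are smooth on $\R\times M$. Finally, smoothness of the metric at a pole means that $\rho^2=\sin^2R\,(1+f\sin^2R)$ with $f$ smooth and even, so $W$ is smooth.
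\end{proof}

\subsection{The Klein-Gordon equation in $(\tau,R)$ coordinates}
Write the volume form of the metric as $\Omega^2\Xi^2\,d\tau\,d\mathrm{vol}_M$, where $\Xi>0$ is smooth and invariant, and let $\phi:=\Xi\psi$. Substituting in the action, we find that \eqref{eq:KG} is equivalent to
\begin{equation}\label{eq:model}
\cD^2\phi+\cP\phi=0,\qquad\cD:=\partial_\tau+b\partial_R,\qquad\cP:=-\Delta_0+W\cL+V+\m\Omega^2,
\end{equation}
where $V=\Omega^2V_0+\Xi^{-1}(\Delta_0-\cD^2)\Xi$ is smooth, invariant and independent of $\m$. The operator $\cP$ is symmetric and elliptic on $M$. The level sets of $t$ and of $\tau$ are compact spacelike Cauchy hypersurfaces. By the energy estimates, duality, interpolation and periodicity, $\|\psi[t]\|_s$ is comparable to the norm $\|\phi[\tau]\|_s$ on the slice $\tau=Tt$, uniformly in $t$. It thus suffices to study \eqref{eq:model}.

We view the coefficients as functions of $\varphi=\omega\tau\in\T^\nu$, with $\nu=1$ in the periodic case. We work simultaneously in two regimes:
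\begin{itemize}[leftmargin=9mm]
\item[(F)] \emph{fixed mass}: $\av W\ne0$, $\m\in\R$, $\lambda:=0$, and constants may depend on $\m$;
\item[(L)] \emph{large mass}: $\av W>0$, $\m\ge0$, $\lambda:=\sqrt\m$, and constants are independent of $\m$.
\end{itemize}
Let $\cH:=L^2(M)\oplus L^2(M)$, $J:=\mathrm{diag}(1,-1)$ and $[v,w]:=\langle Jv,w\rangle$ for vectors $v,w\in\cH$. The following diagonalization is standard; we follow \cite{GW}.

\begin{lemma}\label{lem:diag}
There is an invertible linear change of unknown $(\phi,\cD\phi)\mapsto u\in\cH$, depending smoothly on $\varphi$, such that
\begin{equation}\label{es:norms}
\|\Lambda^su\|\simeq\|\Lambda^{s+1/2}\phi\|+\|\Lambda^{s-1/2}\cD\phi\|,\qquad s\in\R,
\end{equation}
and \eqref{eq:model} becomes $i\partial_\tau u=\mathbf H(\omega\tau)u$. The form $[u,u]$ is conserved, and $\mathbf H-\mathrm{diag}(H_+,H_-)\in\Psi^{-\infty}$. Here $H_\pm\in\Psi^1$ are self-adjoint and invariant, with principal symbols
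\[
b\xi_R\mp p,\qquad p:=\left(1+I^2+W\ell+\lambda^2\Omega^2\right)^{1/2}.
\]
\end{lemma}
\begin{proof}
Write $\dot B=[\cD,B]$. There is an invariant $B\in\Psi^1$ with principal symbol $p$ such that $i\dot B-B^2+\cP\in\Psi^{-\infty}$. Indeed, an error in $\Psi^r$, $r\le1$, with principal symbol $e$ is improved by one order on adding to $B$ a quantization of $e/2p$, and we take an asymptotic sum. In the same way we find an invariant self-adjoint $\cN\in\Psi^{1/2}$ with $\cN^2-B-B^*\in\Psi^{-\infty}$. Modifying $\cN$ and then $B$ by elements of $\Psi^{-\infty}$, we arrange that $\cN\ge c\Lambda^{1/2}$ and $\cN^2=B+B^*$. Set
\[
u_+:=\cN^{-1}(B^*\phi-i\cD\phi),\qquad u_-:=\cN^{-1}(B\phi+i\cD\phi).
\]
Then $\phi=\cN^{-1}(u_++u_-)$, and \eqref{es:norms} follows. The equation for $B$ and its adjoint give $\cD(\cN u_+)=iB^*\cN u_+$ and $\cD(\cN u_-)=-iB\cN u_-$, modulo $\Psi^{-\infty}\phi$. Finally,
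\begin{equation}\label{eq:charge}
[u,u]=2\operatorname{Im}\langle\cD\phi,\phi\rangle
\end{equation}
is conserved. Hence $J\mathbf H$ is symmetric, and so are the diagonal entries $H_\pm$ of $\mathbf H$.
\end{proof}

\noindent
In particular, the propagator over bounded times is uniformly bounded for each norm $\|\Lambda^s\cdot\|$.

\subsection{Proof of Proposition \ref{prop:twist}}
With $r=\tan x$ and $N=A/\cos^2x$, the metric \eqref{eq:ads} is $g_2+r^2d\sigma^2$, where
\[
g_2=-Ne^{-2\delta}dt^2+N^{-1}dr^2=\Omega^2(-d\tau^2+dR^2),\qquad r=\Omega\rho .
\]
Let $\square_0=-\partial_\tau^2+\partial_R^2$. Let $\square=\Omega^{-2}\square_0$ be the wave operator of $g_2$ and $\mathcal K=-\square\log\Omega$ its Gauss curvature. Since $\square_0\log\sin R=-\sin^{-2}R$,
\[
W+\square_0\log\frac\rho{\sin R}=\Omega^2\left(r^{-2}+\square\log r+\mathcal K\right).
\]
The function $\log(\rho/\sin R)$ is smooth, periodic in $\tau$ and even at $R=0,\pi/2$, so the second term on the left has zero average. Set $\mathfrak m:=(1+r^2-N)/r^2=(1-A)/\sin^2x$. The angular part and the two-dimensional trace of the Einstein equations give
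\[
\frac{\square r}r=2+(d-2)\mathfrak m,\qquad\mathcal K=-1+\frac{(d-1)(d-2)}2\mathfrak m+\frac12g^{-1}(d\Phi,d\Phi).
\]
Integrating over one period, we obtain
\[
\iint W\,d\tau\,dR=\frac12\iint\left(d(d-1)\mathfrak m+g^{-1}(d\Phi,d\Phi)\right)e^{-\delta}\,dt\,dr .
\]
Let $\mathfrak e:=N^{-1}e^{2\delta}(\partial_t\Phi)^2+N(\partial_r\Phi)^2\ge|g^{-1}(d\Phi,d\Phi)|$. The constraint equations give $\partial_r(r^d\mathfrak m)=r^{d-1}\mathfrak e/(d-1)$ and $\partial_r\delta\le0$. Therefore
\[
\int_0^\infty\mathfrak m\,e^{-\delta}dr=\int_0^\infty\frac{r^{d-1}\mathfrak e}{d-1}\int_r^\infty s^{-d}e^{-\delta(t,s)}ds\,dr\ge\frac1{(d-1)^2}\int_0^\infty\mathfrak e\,e^{-\delta}dr,
\]
and the left side is finite because $\mathfrak m=O(r^{-2})$ at infinity. It follows that
\[
\iint W\,d\tau\,dR\ge\frac1{2(d-1)}\iint\mathfrak e\,e^{-\delta}\,dt\,dr>0 .\qquad\qed
\]

\section{Barriers in frequency}\label{se:bar}
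\noindent
In this section $\nu\ge1$ is arbitrary. We prove the following statement in both regimes.

\begin{prop}\label{prop:bar}
There is a constant $C_0\ge2$, which we take to be a power of $2$, with the following property. For every $E\ge1$ there is a smooth family $\Pi_E(\varphi)$ of orthogonal projectors of $\cH$, commuting with $J$, such that
\begin{equation}\label{eq:bar}
\one_{\Lambda\le E/C_0}\le\Pi_E\le\one_{\Lambda\le C_0E},\qquad\op\Pi_E+i[\mathbf H,\Pi_E]=O(E^{-\infty}).
\end{equation}
\end{prop}

\subsection{Invariant tori of nearly radial rays}
We need a KAM theorem with small twist and uniform bounds in $C^\infty$. We include a proof, by the Newton scheme of \cite{LGJV}. The angle $\vartheta$ may have period $2\pi$ or $\pi$.

\begin{prop}\label{prop:kam}
Let $(\omega,\alpha)$ be Diophantine. Consider the Hamiltonians $h(\omega\tau,\vartheta,I)$ given by
\[
h=\alpha I+qf,\qquad f=f_0+qf_1,\qquad\av{f_0}(I)=\kappa/I,
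\]
where $f_0,f_1$ range in a bounded subset of $C^\infty(\T^{\nu+1}\times(1/2,3))$ and $|\kappa|\ge c>0$. There is $q_0>0$ such that, for $0\le q\le q_0$, there exist $I_*\in[1,2]$, $\beta\in\R$ and functions $X(\varphi,y)$, $S(\varphi,\vartheta)$ with the following properties.
\begin{itemize}[leftmargin=5.5mm]
\item $(\omega,\beta)$ is Diophantine, with uniform constants.
\item $X-y$ and $S$ are periodic and are $O(q)$ in every $C^N$ norm, uniformly.
\item For all $(\varphi_0,y_0)$, the curve $\vartheta=X(\varphi,y)$, $I=I_*+\partial_\vartheta S(\varphi,\vartheta)$, with $(\varphi,y)=(\varphi_0+\omega\tau,y_0+\beta\tau)$, solves Hamilton's equations.
\end{itemize}
\end{prop}
\begin{proof}
The case $q=0$ is trivial, so let $q>0$.

\emph{The frequency.} We look for $\beta=\alpha+q\beta_1$ with $\beta_1\in\{-\kappa/I^2:5/4\le I\le7/4\}$. These $\beta$ fill an interval of length $\gtrsim q$. Let $\gamma,\iota$ be the constants of $(\omega,\alpha)$ and $\iota'=2\iota+\nu+3$. The inequality $|\omega\cdot l+\beta j|\ge\frac\gamma2|(l,j)|^{-\iota'}$ is automatic if $j=0$ or $|(l,j)|\le L:=c'q^{-1/(\iota+1)}$, with $c'$ small. The other indices remove a set of measure $O(L^{\nu+1-\iota'})=O(q^2)$. We fix one of the remaining $\beta$ and write $\partial:=\op+\beta\partial_y$.

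\emph{The equation.} We seek $X=y+qu$ and $Y=I_0+qv$, with $I_0$ constant, such that $\partial X=h_I(\varphi,X,Y)$ and $\partial Y=-h_\vartheta(\varphi,X,Y)$. For $z=(u,v,I_0)$, this reads $F(z)=0$, where
\[
F_1:=\beta_1+\partial u-f_I(\varphi,X,Y),\qquad F_2:=\partial v+f_\vartheta(\varphi,X,Y).
\]
Define $z_0$ by $-\kappa/I_0^2=\beta_1$, $\partial u=\partial_If_0(\varphi,y,I_0)-\beta_1$ and $\partial v=-\partial_\vartheta f_0(\varphi,y,I_0)$. Then $z_0$ is bounded in $C^\infty$ and $F(z_0)=O(q)$.

\emph{The Newton step.} Let $G_1=F_1/X_y$, $G_2=X_yF_2-Y_yF_1$ and $Q=f_{II}(\varphi,X,Y)/X_y^2$. The identity
\begin{equation}\label{eq:exact}
qG_2=\partial(YX_y)-\partial_y\big(Y\partial X-h(\varphi,X,Y)\big)
\end{equation}
shows that $\av{G_2}=0$. Moreover $\av Q=2\kappa/I_0^3+O(q)$ stays away from zero. We can thus set
\[
a_2:=a_0-q\,\partial^{-1}G_2,\qquad a_1:=q\,\partial^{-1}(Qa_2-G_1),
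\]
where the constant $a_0$ is fixed by $\av{Qa_2-G_1}=0$. We vary $(X,Y)$ by $a_1(X_y,Y_y)+a_2(0,1/X_y)$. This amounts to varying $z$ by
\[
\zeta:=\left(X_y\,\partial^{-1}(Qa_2-G_1),\ \ v_ya_1-\frac{a_0u_y+\partial^{-1}G_2}{X_y},\ \ a_0\right),
\]
which contains no negative power of $q$. The linearization of $qF$ with respect to $(X,Y)$ sends $(X_y,Y_y)$ to $q\partial_yF$, and $(0,1/X_y)$ to $-qQ(X_y,Y_y)-q(0,\partial_yF_1/X_y^2)$. Hence
\[
F+DF\,\zeta=a_1\partial_yF-a_2\left(0,\partial_yF_1/X_y^2\right).
\]
In the rest of this proof, $|\cdot|_N$ is the $C^N$ norm. By the tame estimates for products and compositions, there are $\mu\ge2$ and $c_0>0$ such that, for $|z-z_0|_{2\mu}\le c_0$ and uniformly in $q$,
\[
|F|_N+|\zeta|_N\le C_N(1+|z|_{N+\mu}),\qquad|\zeta|_1\lesssim|F|_\mu,\qquad|F+DF\,\zeta|_0\lesssim|F|_\mu^2 .
\]

\emph{The iteration.} Let $z_{j+1}=z_j+\mathcal S_j\zeta(z_j)$, where $\mathcal S_j$ is a standard smoothing operator at frequency $L_j$, $L_{j+1}=L_j^{3/2}$ and $L_0\ge2$. While the iterates stay in the ball, $1+|z_{j+1}|_N\le C_NL_j^\mu(1+|z_j|_N)$ for $N\ge\mu$. As $\prod_{i<j}L_i\le L_j^2$, we get $|F(z_j)|_N+|\zeta(z_j)|_N\le C_N'L_j^{3\mu}$ for all $N$, with $C_N'$ independent of $L_0$. Suppose that $|F(z_j)|_0\le L_j^{-1}$. Interpolation with a high norm gives successively
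\[
|F(z_j)|_\mu+|\zeta(z_j)|_1\lesssim L_j^{-9/10},\qquad|\zeta(z_j)|_N\lesssim_NL_j^{-4/5}\quad\forall N .
\]
It follows that
\[
|F(z_{j+1})|_0\lesssim|F(z_j)|_\mu^2+|\zeta(z_j)|_1^2+L_j^{-1}|\zeta(z_j)|_2\lesssim L_j^{-9/5}.
\]
If $L_0$ is large, this is at most $L_{j+1}^{-1}$ and the iterates stay in the ball. The induction starts if $q_0$ is small. The sequence converges in every $C^N$, with uniform bounds, to a zero of $F$.

By \eqref{eq:exact}, the $y$-average $I_*$ of $YX_y$ is annihilated by $\op$, hence constant. Thus $Y=I_*+\partial_\vartheta S(\varphi,X)$ with $S$ periodic and $O(q)$.
\end{proof}

\subsection{Normal form near a torus}
Fix $H=H_+$ or $H_-$, a large $E=1/\hbar$, and an eigenspace $\mathfrak h\subset L^2(M)$ of $\cL$, with eigenvalue $\ell_0$. Assume that
\[
q:=\hbar^2(\ell_0+\lambda^2)\le q_0,
\]
with $q_0<c_1/2$ small. All estimates below are uniform in $E$, $\ell_0$ and $\lambda$. Let $\cX=\chi(-\hbar^2\Delta_M)$, where $\chi\in C_c^\infty(0,\infty)$ is real and equals $1$ on $[1/25,25]$. Then $H^\flat:=\cX H\cX\in\hbar^{-1}\Psi_\hbar$. On $\cR\cap\{\ell=\hbar^2\ell_0,\ \ell'=0\}$, the principal symbol of $\hbar H^\flat$ is
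\[
h=bI\mp\left(I^2+q\left(aW+(1-a)\Omega^2\right)\right)^{1/2},\qquad a:=\frac{\ell_0}{\ell_0+\lambda^2},
\]
with $a:=1$ if $q=0$. By Lemma \ref{lem:chart}(1), this has the form required in Proposition \ref{prop:kam}, with $\alpha=b\mp1$ and $2\kappa=\mp(a\av W+(1-a)\av{\Omega^2})$. The number $\kappa$ stays away from zero, because $a=1$ in regime (F) and both averages are positive in regime (L). We obtain $I_*,\beta,X,S$. Set
\[
K_*:=\lfloor EI_*\rfloor,\qquad w:=E^{1/4},\qquad P_w:=\one_{|K-K_*|\le w}.
\]
For a unitary family $\cT(\varphi)$, we write $H^\cT:=\cT^*H\cT-i\cT^*\op\cT$ for the transformed generator, so that
\begin{equation}\label{eq:cov}
\op(\cT\Pi\cT^*)+i[H,\cT\Pi\cT^*]=\cT\left(\op\Pi+i[H^\cT,\Pi]\right)\cT^* .
\end{equation}

\begin{lemma}\label{lem:nf}
There are an invariant unitary family $\cT(\varphi)$, equal to the identity where $K\notin(E/2,3E)$, and a real function $e(\varphi)$, such that $H^\sharp:=(H^\flat)^\cT$ belongs to $\hbar^{-1}\Psi_\hbar$ and, on $\mathfrak h$,
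\[
\left|P_w\left(H^\sharp-e-\beta K\right)P_w\right|_N\lesssim_NE^{-1/2},\qquad\forall N .
\]
\end{lemma}
\begin{proof}
Let $X_s=y+s(X-y)$ for $s\in[0,1]$. The maps
\[
(y,I)\mapsto\left(X_s,\ I_*+s\,\partial_\vartheta S(\varphi,X_s)+\frac{I-I_*}{\partial_yX_s}\right)
\]
form the flow of Hamiltonians which are affine in $I$, periodic in the angle and $O(q)$. Multiply these by a cutoff in $(I,\ell,\ell')$ which is supported in $\cR$ and equals $1$ for $3/4\le I\le5/2$ and $\ell,\ell'\le c_1/2$. Quantize the result by invariant self-adjoint operators $\cG_s\in\Psi_\hbar$. Multiplying on both sides by a cutoff in $\hbar K$, we may assume that $\cG_s$ vanishes where $K\notin(E/2,3E)$. Let $i\hbar\partial_s\cT_s=\cG_s\cT_s$, $\cT_0=1$. By Egorov's theorem,
\[
\hbar(H^\flat)^{\cT_1}=\cT_1^*\,\hbar H^\flat\,\cT_1-\int_0^1\cT_s^*(\op\cG_s)\cT_s\,ds\in\Psi_\hbar,
\]
and its principal symbol $h^\sharp$ is the classical Hamiltonian in the new variables. In these variables $\Gamma=\{I=I_*,\ \ell=\hbar^2\ell_0,\ \ell'=0\}$ is invariant, with $\dot\vartheta=\beta$. By Lemma \ref{lem:chart}(2), $\partial_\vartheta h^\sharp=0$ and $\partial_Ih^\sharp=\beta$ on $\Gamma$. In particular $h^\sharp=e_0(\varphi)$ there. Let $Y=\hbar K-I_*$. Lemma \ref{lem:chart}(3) gives invariant self-adjoint $C_i\in\Psi_\hbar$ such that
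\begin{equation}\label{eq:div}
\cX\left(\hbar(H^\flat)^{\cT_1}-e_0-\beta Y\right)\cX=YC_1Y+C_2\,\hbar^2(\cL-\ell_0)+C_3\,\hbar^2\cL'+\hbar C_4 .
\end{equation}
Let $c(\varphi,\vartheta)$ be the principal symbol of $C_4$ on $\Gamma$, and solve $(\op+\beta\partial_\vartheta)g_0=\av c-c$. Cut off and quantize $g_0$ as above, which gives $\cG\in\Psi_\hbar$, and let $\cT=\cT_1e^{i\cG}$. The last factor changes the generator by an element of $\Psi_\hbar$ whose principal symbol on $\Gamma$ is $(\op+\beta\partial_\vartheta)g_0$. Thus \eqref{eq:div} holds for $\cT$, with a new $C_4$ whose principal symbol equals $\av c$ on $\Gamma$. By Lemma \ref{lem:chart}(3) again,
\[
C_4=\av c\cX^2+C_5Y+C_6\,\hbar^2(\cL-\ell_0)+C_7\,\hbar^2\cL'+\hbar C_8,\qquad C_i\in\Psi_\hbar .
\]
On $\mathfrak h$ we have $\cL=\ell_0$, $\cL'=0$, $\cX P_w=P_w$ and $\|YP_w\|\lesssim\hbar w$. With $e=Ee_0-\beta EI_*+\av c$, the operator in the statement is therefore $O(\hbar w^2)=O(E^{-1/2})$ in each norm $|\cdot|_N$.
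\end{proof}

\begin{lemma}\label{lem:av}
Let $Z_0(\varphi)$ be self-adjoint on $P_w\mathfrak h$, with $|Z_0|_N\lesssim_N\epsilon\le1$ for all $N$. For every $r\ge1$ there is a unitary family $\cT'(\varphi)$ on $P_w\mathfrak h$, with $|\cT'|_N\lesssim_{N,r}1$, such that $(\beta K+Z_0)^{\cT'}=\beta K+D+O(\epsilon^r)$ and $[D,K]=0$.
\end{lemma}
\begin{proof}
Suppose that the generator is $\beta K+D+Z$, where $D=O(\epsilon)$ is constant and commutes with $K$, and $Z=O(\epsilon^j)$ in all the norms $|\cdot|_N$. Let $D'$ be the average of $e^{i\vartheta K}Ze^{-i\vartheta K}$ over $\T^{\nu+1}$. Fourier series give a self-adjoint solution $G$ of $\op G+i\beta[K,G]=D'-Z$, with $G=O(\epsilon^j)$ in all norms. Conjugation by $e^{iG}$ produces the generator
\[
\beta K+D+Z+\int_0^1e^{-isG}\left(D'-Z+i[D+Z,G]\right)e^{isG}ds=\beta K+D+D'+O(\epsilon^{j+1}),
\]
again in all norms. We start from $D=0$, $Z=Z_0$ and stop after $r-1$ steps.
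\end{proof}

\subsection{Proof of Proposition \ref{prop:bar}}
It suffices to construct a projector for $H=H_\pm$ on each eigenspace $\mathfrak h$ of $\cL$, with uniform bounds. Indeed, the first property in \eqref{eq:bar} implies that $\Pi_E$ commutes with $\Psi^{-\infty}$ up to $O(E^{-\infty})$. For bounded $E$ we take $\one_{\Lambda\le E}$. If $q>q_0$, then $\Lambda>\sqrt{q_0}E$ on $\mathfrak h$, and we take the zero projector. Let now $E$ be large and $q\le q_0$.

Apply Lemma \ref{lem:av} to $Z_0=P_w(H^\sharp-e-\beta K)P_w$ with $\epsilon=E^{-1/2}$, and extend $\cT'$ by the identity. Let $\Pi^0=\one_{K\le K_*}$ and $\Pi^\sharp=\cT'\Pi^0\cT'^*$. By \eqref{eq:cov},
\[
\op\Pi^\sharp+i[\beta K+Z_0,\Pi^\sharp]=O(E^{-r/2}).
\]
We claim that $Z_1:=H^\sharp-e-\beta K-Z_0$ commutes with $\Pi^\sharp$ up to $O(E^{-\infty})$. We have $P_wZ_1P_w=0$, so $[Z_1,\Pi^0]$ only contains blocks of $H^\sharp$ which shift $K$ by at least $w$. It is $O(E^{-\infty})$ by \eqref{es:decay}, since $|H^\sharp|_N\lesssim E$. Next, $\Pi^\sharp-\Pi^0$ acts in the range of $P_w$, and \eqref{es:decay} applied to $\cT'$ gives
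\[
\Pi^\sharp-\Pi^0=P_{w/2}(\Pi^\sharp-\Pi^0)P_{w/2}+O(E^{-\infty}).
\]
Since $Z_1P_w=O(E)$ and $Z_1P_{w/2}=(1-P_w)H^\sharp P_{w/2}=O(E^{-\infty})$, the claim follows.

By \eqref{eq:cov}, the projector $\Pi:=\cT\Pi^\sharp\cT^*$ verifies
\begin{equation}\label{eq:flat}
\op\Pi+i[H^\flat,\Pi]=O(E^{-r/2}).
\end{equation}
It equals $1$ where $K\le E/2$ and $0$ where $K\ge3E$. In case (A), we repeat the construction after the change $R\mapsto-R$. This gives a projector $\widetilde\Pi$ equal to $1$ where $K\ge-E/2$ and to $0$ where $K\le-3E$. We replace $\Pi$ by $\Pi+\widetilde\Pi-1$, which is a projector and still verifies \eqref{eq:flat}.

Let $P^{(1)},P^{(2)},P^{(3)}$ be the spectral projectors of $|K|$ on $[0,E/2]$, $(E/2,3E)$ and $[3E,\infty)$. In all cases we now have $\Pi=P^{(1)}+P^{(2)}\Pi P^{(2)}$. On $\mathfrak h$, $|K|\le\Lambda\lesssim|K|+E$, which gives the first property in \eqref{eq:bar}.

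It remains to replace $H^\flat$ by $H$. On $\mathfrak h$, $\cX$ is a function of $K$ equal to $1$ for $E/3\le|K|\le4E$. Moreover $|H\Lambda^{-1}|_N\lesssim1$, because $H\Lambda^{-1}$ is a bounded family of ordinary pseudo-differential operators of order zero. By \eqref{es:decay},
\[
(H-H^\flat)P^{(2)}=(1-\cX)HP^{(2)}=O(E^{-\infty}),\qquad P^{(3)}(H-H^\flat)P^{(1)}=O(E^{-\infty}).
\]
Hence $[H-H^\flat,\Pi]=O(E^{-\infty})$. We have proved the proposition with error $C_rE^{-r/2}$ for each $r$, with $C_0$ independent of $r$. We conclude by letting $r$ tend to infinity slowly with $E$. \qed

\subsection{Proof of Theorem \ref{th:qp}}
By Proposition \ref{prop:bar}, $u_E:=(1-\Pi_E(\omega\tau))u$ solves $i\partial_\tau u_E=\mathrm{diag}(H_+,H_-)u_E+O(E^{-\infty})u$. Since $H_\pm$ are self-adjoint,
\[
\|\one_{\Lambda>C_0E}\,u(\tau)\|\le\|\one_{\Lambda>E/C_0}\,u(0)\|+C_NE^{-N}|\tau|\sup_{|\tau'|\le|\tau|}\|u(\tau')\| .
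\]
Multiply by $E^s$ and sum the squares over the dyadic $E\ge(1+|\tau|)^{\epsilon/s}$, with $N$ large. The lower frequencies contribute $O((1+|\tau|)^\epsilon\|u(\tau)\|)$. With \eqref{es:norms}, this is \eqref{es:qp}. \qed

\section{The excluded masses}\label{se:mass}
\noindent
From now on the coefficients are $T$-periodic, and $U:u(0)\mapsto u(T)$ is the monodromy operator. It preserves $[\cdot,\cdot]$. For $v\in\cH\setminus\{0\}$, let $\phi$ be the solution with $u(0)=v$, and define the \emph{slope}
\[
\fs(v):=\frac{T\,[v,v]}{\int_0^T\|\Omega\phi\|^2d\tau}.
\]
Along a curve of Floquet solutions, it is the derivative of the mass with respect to the Floquet exponent. Its denominator verifies
\begin{equation}\label{es:obs}
\int_0^T\|\Omega\phi\|^2d\tau\simeq\|\Lambda^{-1/2}v\|^2 .
\end{equation}
Indeed, $\|\Lambda^{-1/2}v\|\simeq\|\phi\|+\|\Lambda^{-1}\cD\phi\|$ on $[0,T]$ by \eqref{es:norms}. On the other hand, in $L^2([0,T]\times M)$,
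\[
\|\Lambda^{-1}\cD\phi\|\lesssim\|\phi\|+\|\Lambda^{-2}\cD^2\phi\|\lesssim\|\phi\| .
\]
The first inequality is the interpolation inequality on $[0,T]$, applied to each mode of $e^{b\tau\partial_R}\phi$. The second one is the equation.

\begin{prop}\label{prop:mass}
Let $\fa\ge6n+9$ be an integer. For each dyadic $E\ge2$ there is a set $\cE_{\fa,E}\subset\R$, which is a union of $O(E^{6n+6})$ intervals of length $O(E^{2-\fa})$, with the following property. Let $\m\notin\cE_{\fa,E}$ and $|z|=1$. If $E$ is large enough, there is $\fs_0\in\R$ with $|\fs_0|\ge E^{-\fa}$ such that
\[
|\fs(v)-\fs_0|\le\tfrac12E^{-\fa}
\]
for all non-zero $v\in\Ran\one_{\Lambda\le C_0E}$ with $\|(U-z)v\|\le E^{-8\fa}\|v\|$.
\end{prop}

\noindent
The sets do not depend on $\m$. According to our conventions, the threshold for $E$ may depend on $\m$ in regime (F), but not in regime (L).

\subsection{Slopes of Hermitian matrix polynomials}
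We begin with a weak form of the Bernstein inequality for rational functions, cf.~\cite{BE}.

\begin{lemma}\label{lem:bern}
Let $f$ be a rational function with at most $N\ge1$ poles, counted with multiplicity, and with $|f|\le1$ on $\R$. If $\theta\in\R$ is at distance at least $\epsilon$ from the poles, then $|f'(\theta)|\le8N/\epsilon$.
\end{lemma}
\begin{proof}
In the upper half-plane, the maximum principle gives $|f(\zeta)|\le\prod_{\operatorname{Im}p>0}|\zeta-\bar p|/|\zeta-p|$, the product being over the poles. If $|\zeta-\theta|\le\epsilon/4N$, this is at most $(\frac{4N+1}{4N-1})^N\le2$. The same bound holds in the lower half-plane, and Cauchy's estimate concludes.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $\cM(\theta)$ be a $D\times D$ matrix polynomial of degree at most $2$, Hermitian for real $\theta$, with $\|\cM'\|\le L$ on $[0,\omega]$, $L\ge1$. Let $0<\eta\le\epsilon$. There is a union of $O(D^3)$ intervals of length $O(L\epsilon)$ such that the following holds for $\m$ outside of it. For each $\theta\in[0,\omega]$ there is $\fs_0\in\R$, $|\fs_0|\ge\epsilon$, such that every unit vector $f$ with $\|(\cM(\theta)-\m)f\|\le\eta$ verifies
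\[
|\langle\cM'(\theta)f,f\rangle-\fs_0|\le144\,D^2\eta/\epsilon .
\]
\end{lemma}
\begin{proof}
By Rellich's theorem \cite{Kato}, $\cM(\theta)$ has real-analytic eigenvalues $m_j(\theta)$ and orthonormal eigenvectors $e_j(\theta)$, and $m_j'=\langle\cM'e_j,e_j\rangle$. The commutator $\ad\cM(\theta)$ is Hermitian for the Hilbert-Schmidt product. Thus $\det(\ad\cM(\theta)-i\eta)$ is a non-zero polynomial of degree at most $2D^2$. Let $\Theta_0\subset[0,\omega]$ be the set of points within $\epsilon$ of its roots, and $\Theta_j:=\{\theta\in[0,\omega]:|m_j'|\le\epsilon\}$.

Each $\Theta_j$ has $O(D^2)$ components. This is clear if $m_j$ is affine. Otherwise, let $Q(\theta,m)$ be an irreducible factor of $\det(\cM(\theta)-m)$ which vanishes on the graph of $m_j$. It has degree at most $2D$. The polynomial $\partial_\theta Q\pm\epsilon\partial_mQ$ is non-zero, since $m_j\mp\epsilon\theta$ is not constant, and it has lower degree than $Q$. By B\'ezout's theorem, $m_j'=\pm\epsilon$ has $O(D^2)$ solutions.

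We exclude the closed $\eta$-neighbourhood of $\bigcup_jm_j(\Theta_0\cup\Theta_j)$, which is covered by intervals as in the statement. Let $\m$ be outside of it and fix $\theta$. If no $m_j(\theta)$ is within $\eta$ of $\m$, there is no $f$ to consider. Otherwise, fix such a $j$. Then $\theta\notin\Theta_0\cup\Theta_j$, and we set $\fs_0:=m_j'(\theta)$. Given $f$, the matrix $x=fe_j(\theta)^*$ has norm one and $\|\ad\cM(\theta)x\|\le2\eta$. The rational function
\[
r(\theta'):=\left\langle(\ad\cM(\theta')-i\eta)^{-1}(\ad\cM(\theta)-i\eta)x,\ (\ad\cM(\theta)+i\eta)x\right\rangle
\]
is bounded by $9\eta$ on $\R$. It has at most $2D^2$ poles, all at distance at least $\epsilon$ from $\theta$. Since
\[
r'(\theta)=-\langle\ad\cM'(\theta)x,x\rangle=\fs_0-\langle\cM'(\theta)f,f\rangle,
\]
the result follows from Lemma \ref{lem:bern}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mass}}
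On $(\R/T\Z)\times M$, consider the symmetric operators
\[
\cM(\theta):=-\Omega^{-1}\left((\cD+i\theta)^2-\Delta_0+W\cL+V\right)\Omega^{-1},\qquad\theta\in[0,\omega].
\]
Let $\cM_E(\theta)$ be the compression to the spectral subspace $-\partial_\tau^2-\Delta_M\le E^4$. We apply Lemma \ref{lem:pencil} to it, with $D\lesssim E^{2n+2}$, $L\lesssim E^2$, $\epsilon=E^{-\fa}$ and $\eta=E^{-3\fa}$. This defines $\cE_{\fa,E}$.

Let $v$ be a unit vector as in the statement, and write $z=e^{i\theta T}$. In regime (L), the existence of $v$ forces $\m\le C_0^2E^2$. We have $\|\Lambda^sv\|\lesssim E^s$ and, by interpolation, $\|\Lambda^s(U-z)v\|\lesssim E^{s-4\fa}$. Choose $\chi\in C_c^\infty(-T,T)$ with $\sum_j\chi(\tau+jT)=1$, and set
\[
\widetilde\phi(\tau):=\sum_{j\in\Z}\chi(\tau+jT)z^{-j}\phi(\tau+jT),\qquad f:=\Omega e^{-i\theta\tau}\widetilde\phi .
\]
The function $f$ is $T$-periodic and $\|f\|_{H^s}\lesssim E^s$. On $[0,T]$, we have $\widetilde\phi-\phi=\chi(\tau-T)(z\phi(\tau-T)-\phi(\tau))$, which is $O(E^{s-4\fa})$ in $H^s([0,T]\times M)$. Using \eqref{eq:model} and \eqref{eq:charge}, we obtain
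\begin{gather*}
\|(\cM(\theta)-\m)f\|\lesssim E^{4-4\fa},\qquad\langle\cM'(\theta)f,f\rangle=T[v,v]+O(E^{1-4\fa}),\\
\|f\|^2=\int_0^T\|\Omega\phi\|^2d\tau+O(E^{-4\fa}).
\end{gather*}
By \eqref{es:obs}, the last integral is $\gtrsim1/E$. Projecting $f$ on the frequencies below $E^2$ changes it by $O(E^{-\infty})$ in $H^2$. The normalized projection $f_E$ thus verifies, for large $E$,
\[
\|(\cM_E(\theta)-\m)f_E\|\le\eta,\qquad\langle\cM_E'(\theta)f_E,f_E\rangle=\fs(v)+O(E^{2-4\fa}).
\]
Lemma \ref{lem:pencil} gives $|\fs(v)-\fs_0|\lesssim E^{4n+4-2\fa}$, which is $o(E^{-\fa})$. \qed

\section{Reducibility of the Klein-Gordon equation}\label{se:red}
\noindent
Let $E_j:=C_0^{2j}$, $\Pi_j:=\Pi_{E_j}(0)$ and $\Pi_j':=\Pi_{j+1}-\Pi_j$. By \eqref{eq:bar}, the $\Pi_j$ form an increasing sequence of projectors of rank $O(E_j^d)$, and $E_j/C_0<\Lambda\le C_0E_{j+1}$ on the range of $\Pi_j'$. Throughout this section we assume that, for some $\fa$ and some large $j_0$,
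\begin{equation}\label{ass:good}
\m\notin\cE_{\fa,E_j}\quad\text{for all }j\ge j_0\text{ such that }\Pi_j\ne0 .
\end{equation}

\subsection{Finite dimensional truncations}
Duhamel's formula, \eqref{eq:bar} and $[\mathbf H,J]\in\Psi^{-\infty}$ give
\[
[U,\Pi_j]=O(E_j^{-\infty}),\qquad(1-\Pi_j)[U,J]=O(E_j^{-\infty}).
\]
The compression $Y=\Pi_jU\Pi_j$ thus verifies $JY^*JY=1+O(E_j^{-\infty})$ on $\Ran\Pi_j$, and $U_j:=Y(JY^*JY)^{-1/2}$ preserves $[\cdot,\cdot]$ exactly. The same procedure, applied to $\frac12\Pi_j'(U+JUJ)\Pi_j'$, gives an operator $U_j'$ on $\Ran\Pi_j'$ which commutes with $J$ and is therefore unitary. Up to $O(E_j^{-\infty})$,
\begin{equation}\label{eq:trunc}
U\Pi_j=U_j\Pi_j,\qquad\Pi_j'U=U_j'\Pi_j',\qquad U_{j+1}=U_j\oplus U_j' .
\end{equation}
Let $0<\delta<1$. We say that an operator $\cU$ is \emph{$\delta$-definite with signs} $\varepsilon(z)=\pm1$ if, for all $|z|=1$ and all $v$,
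\[
\|(\cU-z)v\|\le\delta\|v\|\quad\Longrightarrow\quad\varepsilon(z)[v,v]\ge\delta\|v\|^2 .
\]
By \eqref{es:obs}, the vectors in Proposition \ref{prop:mass} verify $\operatorname{sign}(\fs_0)[v,v]\gtrsim E^{-\fa-1}\|v\|^2$. Set $\delta_j:=\frac12E_j^{-8\fa}$. It follows from \eqref{ass:good} and \eqref{eq:trunc} that, for $j\ge j_0$, $U_j$ is $\delta_j$-definite, and that $U_{j+1}$ and $U_j\oplus U_j'$ are $\delta_{j+1}$-definite with the same signs.

\begin{lemma}\label{lem:krein}
Let $\cU$ act on a $J$-invariant space of dimension $D$ and preserve $[\cdot,\cdot]$. Assume that $\|\cU\|\lesssim1$ and that $\cU$ is $\delta$-definite.
\begin{enumerate}[leftmargin=7mm]
\item The eigenvalues $z$ of modulus one are semi-simple, and their spectral projectors verify $\|P_z\|\le1/\delta$. The operator $\cJ(\cU):=\sum_{|z|=1}\varepsilon(z)P_z$ verifies $\cJ^3=\cJ$ and $J\cJ\ge0$.
\item There is no other eigenvalue in the annulus $\big||\zeta|-1\big|\le\delta/2$. There, the resolvent of the restriction of $\cU$ to $\Ran(1-\cJ^2)$ verifies $\|(\cU-\zeta)^{-1}(1-\cJ^2)\|\lesssim D\delta^{-3}$.
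\item If $\cU'$ is another such operator, with the same signs, then $\|\cJ(\cU)-\cJ(\cU')\|\lesssim D^3\delta^{-5}\|\cU-\cU'\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\cU v=zv$ and $v=(\cU-z)w$, then $[v,v]=[w,(\cU^{-1}-\bar z)v]=0$, so $v=0$. The projector $P_z$ is symmetric for $[\cdot,\cdot]$. Hence $\delta\|P_zv\|^2\le|[P_zv,v]|\le\|P_zv\|\|v\|$ and $[\cJ v,v]=\sum\varepsilon(z)[P_zv,P_zv]\ge0$.

(2) Let $\zeta$ be in the annulus and $\|v\|=1$. If $\|(\cU-\zeta)v\|\le\delta/2$, then $|[v,v]|\ge\delta$ and
\[
\delta\,\big||\zeta|^2-1\big|\le\big|[\zeta v,\zeta v]-[\cU v,\cU v]\big|\lesssim\|(\cU-\zeta)v\| .
\]
This excludes eigenvalues with $|\zeta|\ne1$ and bounds the resolvent by $O(\delta^{-2})$ on the boundary of the annulus. Since $\|1-\cJ^2\|\lesssim D/\delta$, the maximum principle gives the estimate.

(3) Let $\mathcal O_\pm$ be the union of the discs of radius $\delta/4$ centred at the eigenvalues of modulus one and sign $\pm$ of $\cU$ and $\cU'$. Every point of the unit circle within $\delta$ of an eigenvalue has the sign of that eigenvalue, so $\mathcal O_+$ and $\mathcal O_-$ are disjoint. Both $\cJ(\cU)$ and $\cJ(\cU')$ are obtained by integrating the resolvent along $\partial\mathcal O_+-\partial\mathcal O_-$. This contour has length $O(D\delta)$, and on it both resolvents are $O(D\delta^{-3})$ by (1) and (2). We conclude with the resolvent identity.
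\end{proof}

\subsection{A conserved norm}

\begin{prop}\label{prop:norm}
There is a projector $Q$ of finite rank which commutes with $U$, such that $\Lambda^sQ$ is bounded for all $s$ and $U$ has no eigenvalue of modulus one on $\Ran Q$. On $\cH_0:=\ker Q$, the operator $U$ is unitary for an equivalent inner product. If $\Pi_{j_0}=0$, then $Q=0$.
\end{prop}
\begin{proof}
Let $\cJ_j:=\cJ(U_j)\Pi_j+J(1-\Pi_j)$. Since $U_j'$ is unitary and commutes with $J$, we have $\cJ(U_j\oplus U_j')=\cJ(U_j)\oplus J$. Lemma \ref{lem:krein}(3) and \eqref{eq:trunc} give $\cJ_{j+1}-\cJ_j=O(E_j^{-\infty})$. Thus the sequence has a limit $\cJ_\infty$ in norm, and
\begin{equation}\label{eq:limit}
\cJ_\infty-\cJ_j=O(E_j^{-\infty}),\qquad j\ge j_0 .
\end{equation}
As $[\cJ_j,U]\to0$, the limit commutes with $U$. It also verifies $\cJ_\infty^3=\cJ_\infty$ and $J\cJ_\infty\ge0$.

The projector $Q:=1-\cJ_\infty^2$ is within $O(E_j^{-\infty})$ of $Q_j:=1-\cJ_j^2$, whose range lies in $\Ran\Pi_j$. Hence $\Lambda^sQ$ is bounded for all $s$, and $Q$ has finite rank. For $|\zeta|=1$, Lemma \ref{lem:krein}(2) and \eqref{eq:trunc} give
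\[
(U-\zeta)\,Q\,(U_j-\zeta)^{-1}Q_jQ=Q+O(E_j^{-\infty}),
\]
so $U-\zeta$ is invertible on $\Ran Q$. For $v\in\cH_0$, the positivity of $J\cJ_\infty$ gives
\[
\|v\|^2=\|\cJ_\infty^2v\|^2\lesssim\|J\cJ_\infty v\|^2\lesssim[\cJ_\infty v,v]\lesssim\|v\|^2 .
\]
Therefore $[\cJ_\infty\cdot,\cdot]$ is an equivalent inner product on $\cH_0$, and $U$ preserves it. Finally, if $\Pi_{j_0}=0$, then $\cJ_{j_0}=J$. As $j_0$ is large, \eqref{eq:limit} gives $\|Q\|<1$, so $Q=0$.
\end{proof}

\subsection{Bounds in all Sobolev spaces}

\begin{prop}\label{prop:loc}
Let $S$ be a bounded operator on $\cH_0$ which commutes with $U$, extended by zero on $\Ran Q$. For every $s\ge0$, we have $\|\Lambda^sSv\|\le C_s\|S\|\,\|\Lambda^sv\|$, with $C_s$ independent of $S$.
\end{prop}
\begin{proof}
Let $i=j+c$, where $c$ is a large fixed integer and $j$ is large. Let $\Sigma$ be the set of eigenvalues of modulus one of $U_j$, and $\Sigma'$ the spectrum of $U_i'$. We claim that
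\begin{equation}\label{eq:sep}
\operatorname{dist}(\Sigma,\Sigma')\ge\delta_{i+1}.
\end{equation}
Otherwise, there are eigenvectors $v$ of $U_j$ and $v'$ of $U_i'$, with $Jv'=\pm v'$, whose eigenvalues are within $\delta_{i+1}$ of each other. By \eqref{eq:trunc}, Proposition \ref{prop:mass} applies to both at the scale $E_{i+1}$, with the same $z$. Hence $|\fs(v)-\fs(v')|\le1$. On the other hand, \eqref{es:obs} gives $|\fs(v)|\lesssim E_j$ and $|\fs(v')|\gtrsim E_i$, with constants independent of $c$. This is a contradiction when $c$ is large.

By \eqref{eq:sep}, there is a function $f$ on the unit circle, with values in $[0,1]$ and Lipschitz constant $1/\delta_{i+1}$, which equals $1$ on $\Sigma$ and $0$ on $\Sigma'$. We define bounded functions of $U$ by the spectral theorem on $\cH_0$, and extend them by zero on $\Ran Q$.

Let $z\in\Sigma'$ and let $P'$ be the orthogonal projector on the corresponding eigenspace of $U_i'$. Then $P'(U-z)=O(E_j^{-\infty})$, and $f(\zeta)=(\zeta-z)f_z(\zeta)$ with $|f_z|\le1/\delta_{i+1}$. Thus $P'f(U)=O(E_j^{-\infty})$. Summing over the $O(E_j^d)$ eigenvalues,
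\[
\Pi_i'f(U)=O(E_j^{-\infty}).
\]
In the same way, $(1-f)(U)P_z=O(E_j^{-\infty})$ for $z\in\Sigma$. By \eqref{eq:limit}, $(1-Q)\Pi_j=\sum_{z\in\Sigma}P_z\Pi_j+O(E_j^{-\infty})$, so
\[
(1-f)(U)\Pi_j=O(E_j^{-\infty}).
\]
Since $S=f(U)S+S(1-f)(U)$, we conclude that $\Pi_i'S\Pi_{i-c}=O(E_i^{-\infty})\|S\|$. Therefore, for large $i$,
\[
\|\Pi_i'Sv\|\le\|S\|\left(\|(1-\Pi_{i-c})v\|+C_NE_i^{-N}\|v\|\right).
\]
For $s>0$, we multiply by $E_i^s$ and sum the squares. This proves the proposition, since by \eqref{eq:bar}
\[
\|\Lambda^sv\|^2\simeq\|v\|^2+\sum_iE_i^{2s}\|\Pi_i'v\|^2\simeq\|v\|^2+\sum_iE_i^{2s}\|(1-\Pi_i)v\|^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:basis}
Under \eqref{ass:good}, the conclusion of Theorem \ref{th:main} holds, with $\cF$ the space of solutions with data in $\Ran Q$.
\end{prop}
\begin{proof}
Let $\cH_0^s$ be the intersection of $\cH_0$ with the domain of $\Lambda^s$. As $Q$ is smoothing, these spaces form an interpolation scale and are dense in one another. Apply Proposition \ref{prop:loc} to the powers of $U$. The orbit of each $v\in\cH_0^1$ is bounded in $\cH_0^1$, hence relatively compact in $\cH_0$. A unitary operator with a dense set of relatively compact orbits has pure point spectrum. Let $(e_j)$ be a basis of eigenvectors, orthonormal for the inner product of Proposition \ref{prop:norm}.

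All the operators $e_j\mapsto a_je_j$ with $|a_j|\le1$ commute with $U$, so they are uniformly bounded on each $\cH_0^s$. Taking those of rank one, we see that each $e_j$ is smooth. The partial sums of the expansion of $v\in\cH_0^{s+1}$ are bounded in $\cH_0^{s+1}$ and converge in $\cH_0$, so they converge in $\cH_0^s$. By density, they converge for all $v\in\cH_0^s$. Averaging over the signs $a_j=\pm1$ gives
\[
\Big\|\Lambda^s\sum_jc_je_j\Big\|^2\simeq\sum_j|c_j|^2\|\Lambda^se_j\|^2 .
\]
Interpolation between these weighted $\ell^2$ spaces shows that $\|\Lambda^se_j\|\simeq\|\Lambda e_j\|^s$. Order the $e_j$ so that $\|\Lambda e_j\|$ increases. The min-max principle, the eigenvalue count for $\Delta_M$ and the finite codimension of $\cH_0$ give $\|\Lambda e_j\|\simeq j^{1/d}$. In this proof, constants may depend on $\m$.

Let $\psi_j$ be the solution with data $e_j$. The operator $U$ represents the translation $t\mapsto t+1$, and it only changes the phases of the coefficients $c_j$. Thus \eqref{es:main} holds at integer times, and the energy estimates extend it to all times. In particular the series converges uniformly in $t$. Each term is an exponential times a periodic function, so the sum is almost-periodic.
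\end{proof}

\subsection{Proof of Theorems \ref{th:main}, \ref{th:stab} and \ref{th:ads}}
In regime (F), define
\[
\cE:=\bigcap_{\fa\ge6n+9}\ \limsup_{E\to\infty}\cE_{\fa,E},
\]
where $E$ is dyadic. The series $\sum_EE^{6n+6}E^{(2-\fa)r}$ converges for $r>(6n+6)/(\fa-2)$. Hence the $\fa$-th set has Hausdorff dimension at most $(6n+6)/(\fa-2)$, and $\cE$ has dimension zero. If $\m\notin\cE$, then \eqref{ass:good} holds for some $\fa$ and all large $j_0$. Proposition \ref{prop:basis} gives Theorem \ref{th:main}.

In regime (L), fix $\fa$ and let $j_0$ be the largest integer with $C_0E_{j_0}<\sqrt\m$. Then $\Pi_{j_0}=0$, because $\Lambda>\sqrt\m$. All the constants up to Proposition \ref{prop:norm} are independent of $\m$, so $j_0$ is large enough once $\m$ exceeds some $\m_\fa$. Let $\cE_\fa^\star$ consist of $[0,\m_\fa]$ and of those $\m\ge0$ which belong to $\cE_{\fa,E}$ for some dyadic $E\ge\sqrt\m/C_0$. For $\m\notin\cE_\fa^\star$, assumption \eqref{ass:good} holds and $Q=0$, so $\cF=\{0\}$. For $\m_0>\m_\fa$,
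\[
|\cE_\fa^\star\cap[\m_0,\infty)|\lesssim\sum_{E\ge\sqrt{\m_0}/C_0}E^{6n+8-\fa}\lesssim\m_0^{(6n+8-\fa)/2}.
\]
Theorem \ref{th:stab} follows with $\cE^\star:=\bigcap_\fa\cE_\fa^\star$.

Finally, Theorem \ref{th:ads} is case (C) of these arguments and of the proof of Theorem \ref{th:qp}. \qed

\end{document}
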